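# Complete embedded minimal surfaces whose Gauss map omits four points are Scherk surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fujimoto proved that the Gauss map of a complete nonflat minimal surface in $\mathbb R^3$ omits at most four points. We prove that the only embedded surfaces attaining this bound are the singly and doubly periodic Scherk surfaces. This proves the Four Point Conjecture of Meeks, Pérez and Ros, without its hypothesis of properness. We also settle Osserman's problem on omitted values for immersed surfaces of finite total curvature with vanishing flux.

## 1. Introduction

All surfaces are connected, oriented and without boundary. *Embedded* means injectively immersed.

After work of Osserman and Xavier, Fujimoto [6] proved that the Gauss map of a complete nonflat minimal surface in $\mathbb R^3$ omits at most four points. In $\mathbb R^m$, he proved that a nondegenerate Gauss map omits at most $m(m+1)/2$ hyperplanes in general position [7]. Katsuta [10] recently completed the proof that this number is attained for every $m\ge3$. It is natural to ask which surfaces attain Fujimoto's bounds.

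Immersed extremal surfaces in $\mathbb R^3$ form an infinite-dimensional family (see Section 7). For embedded surfaces, Meeks, Pérez and Ros conjectured rigidity.

**Four Point Conjecture** [13, Conjecture 15.16]. *If the Gauss map of a nonflat properly embedded minimal surface in $\mathbb R^3$ omits four points, then the surface is a singly or doubly periodic Scherk surface.*

As reported in [13], they proved this for periodic surfaces whose quotient has finite topology. To our knowledge, that is the best previous result. Bi [1] recently characterized the catenoid and the singly periodic Scherk surfaces by a different hypothesis, density two at infinity. We use neither result.

**Theorem A.** *A nonflat complete embedded minimal surface in $\mathbb R^3$ whose Gauss map omits four points is a singly or doubly periodic Scherk surface.*

No assumption is made on properness, topology, symmetry, curvature or area growth. Thus, apart from planes and Scherk surfaces, the Gauss map of a complete embedded minimal surface omits at most three points. Three is attained by Karcher's symmetric saddle tower with six wings [9]. We do not classify the surfaces that omit two or three points.

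Our second result concerns finite total curvature. Osserman [14] proved that in this case at most three points are omitted, and asked whether three can occur. He excluded genus zero, and Weitsman–Xavier [16] and Fang [4] excluded small total curvature. A general solution was announced in [8], but the problem is listed as open in [10, 11, 12].

**Theorem B.** *Suppose that the Gauss map of a nonflat complete immersed minimal surface of finite total curvature omits three points. Let $e$ be a unit normal to the affine plane through these points. Then some closed curve has nonzero flux in the direction $e$. In particular, if the flux vanishes, the Gauss map omits at most two points, and this bound is sharp.*

The last statement covers all immersed algebraic null curves in $\mathbb C^3$ other than lines. Osserman's problem with arbitrary flux is not settled here.

**Outline.** Four omitted values determine a holomorphic function $\sigma$ on the surface, and Theorem A reduces to showing that $\sigma$ is constant. The main step is a gradient estimate for a high power $\sigma^N$ (Proposition 8). If it failed for all $N$, a blow-up would give a Scherk surface together with an infinitesimal deformation preserving its Gauss map. A period computation excludes this deformation. The estimate makes $\sigma$ constant if it is bounded, and a second maximum principle argument shows that it is bounded.

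We use several standard ideas: Calabi's barrier for the distance function, penalized minimization as in Ekeland's principle, and the construction of a Jacobi function from two nearby sheets. Beyond classical facts [15], we need the theorem of do Carmo–Peng [3] and Fischer-Colbrie–Schoen [5]: *a complete orientable minimal surface in $\mathbb R^3$ with a positive Jacobi function is a plane.*

## 2. The function $\sigma$

Put
$$v(z)=\left(\tfrac12(1-z^2),\ \tfrac i2(1+z^2),\ z\right).$$
A conformal minimal immersion $X:M\to\mathbb R^3$ with Gauss map $g$ has the form $X=\operatorname{Re}\int\Phi$. Here $\Phi=v(g)\omega$ is holomorphic, has no zeros, and has purely imaginary periods. The flux along a closed curve is $\operatorname{Im}\oint\Phi$.

In Sections 2–6, fix distinct $a_1,\dots,a_4\in\mathbb C$. All immersions considered are complete and nonflat, and their Gauss maps omit these values. Set
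$$\Sigma=\widehat{\mathbb C}\setminus\{a_1,\dots,a_4\},\qquad P(z)=\prod_j(z-a_j),\qquad \Phi_0=\frac{v(z)\,dz}{P(z)}.$$
The form $\Phi_0$ is holomorphic and has no zeros on $\Sigma$, including at $\infty$. Therefore
$$g^*\Phi_0=\sigma\Phi \tag{1}$$
defines a holomorphic function $\sigma=dg/(P(g)\omega)\not\equiv0$ on $M$.

Near $a_j$ put $\zeta=\log\bigl(r_0/(z-a_j)\bigr)$, with $r_0>0$ small. Choose a smooth function $s:\Sigma\to[1,\infty)$ and a smooth conformal metric $\gamma_0$ on $\Sigma$ such that:

- $\{s>2\}$ consists of four punctured discs about the $a_j$, with disjoint closures;
- $s=\operatorname{Re}\zeta$ and $\gamma_0=|d\zeta|^2$ on these discs;
- $|ds|_{\gamma_0}\le1$ everywhere.

Then $\gamma_0=\lambda|\Phi_0|^2$, with $\lambda$ bounded between positive constants. Give $M$ the complete metric $\gamma=\lambda(g)|\Phi|^2$. Distances $d$, balls $B(x,R)$, gradients and Laplacians refer to $\gamma$. For holomorphic $f$, we write $|\nabla f|=|\nabla\operatorname{Re}f|$. We also write $s$ for $s\circ g$, and $D(r)=\{w\in\mathbb C:|w|<r\}$.

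By (1),
$$g^*\gamma_0=|\sigma|^2\gamma,\qquad |\nabla s|\le|\sigma|. \tag{2}$$
If $\xi$ is a local coordinate on $\Sigma$, then (1) shows that $d(\xi\circ g)/\sigma$ is a holomorphic form without zeros. Taking $\xi=\zeta$, we find:
$$\text{on }\{s>2\}\subset M,\quad \gamma\text{ is flat},\quad \Delta s=0,\quad|\nabla s|=|\sigma|. \tag{3}$$
Replacing $X$ by $tX$, with $t>0$, multiplies distances by $t$, divides $\sigma$ by $t$, and leaves $s$ unchanged.

**Lemma 1.** (a) *Let $K\subset\Sigma$ be compact. There is $r_K>0$ with the following property. If $g(x)\in K$, $R\le1$ and $|\sigma|\le2$ on $B(x,R)$, there is a holomorphic map $\iota:D(r_KR)\to B(x,R)$ with*
$$\iota(0)=x,\qquad(\xi\circ g\circ \iota)'=\sigma\circ \iota.$$
*Here $\xi=z$ if $|g(x)|\le1$, and $\xi=1/z$ otherwise. The metric $\iota^*\gamma$ is comparable to $|dw|^2$, with constants depending only on $K$.*

(b) *There is a constant $C$, independent of $X$, such that if $|\sigma|\le1$ on $B(x,R)$, then*
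$$|\nabla\sigma|(x)\le \frac{C}{\min(R,s(x))}.$$

*Proof.* (a) By (2), on a ball about $x$ of radius comparable to $R$, the map $g$ stays in a small coordinate disc about $g(x)$. There $\eta=d(\xi\circ g)/\sigma$ defines a flat metric $|\eta|^2$ uniformly comparable to $\gamma$. By completeness, its exponential map is defined on $D(r_KR)$. Take this map as $\iota$, normalized by $\iota^*\eta=dw$.

(b) If $s(x)\le4$, use (a) and Cauchy's estimate. Otherwise, by (2) and (3), the ball of radius $\min(R,s(x)/2)$ about $x$ is flat. Apply Cauchy's estimate to $\sigma\circ\exp_x$. ∎

For a ball $B(x,R)$ we use the cutoff
$$\delta=\frac{R^2-d(x,\cdot)^2}{R}.$$
It is $2$-Lipschitz on the ball, and $B(q,\delta(q)/2)\subset B(x,R)$ for every $q\in B(x,R)$.

**Lemma 2.** *Suppose that $0<r\le\delta(q)$ and $B(q,r)$ is flat. Then*
$$\Delta\log\delta\,(q)\ge-\frac{12}{r\,\delta(q)}$$
*in the barrier sense: a smooth function touching $\log\delta$ from below at $q$ satisfies this inequality.*

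*Proof.* We follow Calabi [2]. Use the local isometry $\exp_q:D(r)\to M$. Let $w'$ lie in the direction of a minimizing geodesic from $q$ to $x$, with $|w'|=\min(d(x,q),r/2)$. The function
$$\bar d(w)=d(x,q)-|w'|+|w-w'|$$
dominates $d(x,\exp_qw)$, with equality at $0$. Its square is smooth near $0$, and $\Delta\bar d^{\,2}(0)\le4+4R/r\le8R/r$. Thus $\bar\delta=(R^2-\bar d^{\,2})/R$ satisfies $|\nabla\bar\delta|\le2$ and $\Delta\bar\delta\ge-8/r$ at $0$. The function $\log\bar\delta$ is the required barrier. ∎

**Lemma 3.** *Let $X_k:M_k\to\mathbb R^3$ be a sequence of immersions, and let $q_k\in M_k$. Suppose that*
$$g_k(q_k)\to z_0\in\Sigma,\qquad\sigma_k(q_k)\to1/c,\qquad|c|=1,$$
*and that $\limsup_k\sup_{B(q_k,R)}|\sigma_k|\le1$ for every $R$. Let $\pi:\mathbb D\to\Sigma$ be a universal covering with $\pi(0)=z_0$.*

*Then there are points $o_k\to0$ and holomorphic maps $\psi_k$ into $M_k$, defined on discs exhausting $\mathbb D$, such that*
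$$\psi_k(o_k)=q_k,\qquad g_k\circ\psi_k=\pi,\qquad\sigma_k\circ\psi_k\to1/c\quad\text{locally uniformly}.$$

*Proof.* Suppose that $d(q_k,x_k)$ is bounded, $g_k(x_k)$ lies in a compact set $K$, and $\sigma_k(x_k)\to1/c$. Apply Lemma 1(a) at $x_k$ with $R=1$. Montel's theorem and the maximum principle give $\sigma_k\circ \iota_k\to1/c$. Hence
$$\xi(g_k(\iota_k(w)))-\xi(g_k(x_k))\to w/c.$$
So for large $k$, the map $g_k$ has a holomorphic right inverse through $x_k$, on a disc about $g_k(x_k)$ whose radius depends only on $K$. On its image, $\sigma_k\to1/c$ uniformly.

Taking $x_k=q_k$ defines $\psi_k$ near $0$. For any $\rho<1$, a bounded number of repetitions continues $\psi_k$ along all radii of $D(\rho)$, and hence to $D(\rho)$. The points reached stay at bounded distance from $q_k$, by (2). Finally let $\rho\to1$ slowly with $k$. ∎

## 3. The model surfaces

Fix $c\ne0$ and put
$$\Theta=c\,\Phi_0,\qquad Y=\operatorname{Re}\int\pi^*\Theta:\mathbb D\to\mathbb R^3.$$
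This is a complete nonflat minimal immersion, known as a Voss surface. Let $G\subset\mathbb R^3$ be the image of the period homomorphism $\operatorname{Re}\oint\Theta:\pi_1(\Sigma)\to\mathbb R^3$. Let $S\to\Sigma$ be the covering corresponding to its kernel. The deck group of $S$ is the abelian group $G$, and the image of $Y$ is invariant under translation by $G$.

Write the period of $\Theta$ around $a_j$ as $T_j+i\nu_j$, and let $n_j\in\mathbb S^2$ be the normal corresponding to $a_j$. This period is a nonzero multiple of $v(a_j)$. Consequently
$$0\ne T_j\perp n_j,\qquad\nu_j=\pm\, n_j\times T_j,\qquad\sum T_j=\sum\nu_j=0, \tag{4}$$
where the sign is independent of $j$. The $T_j$ generate $G$.

**Lemma 4.** *Suppose that $Y$ has no transverse self-intersections. After a rotation of $\mathbb R^3$,*
$$\Theta=\frac{c'\,v(z)\,dz}{(z^2-\alpha^2)(z^2-\bar\alpha^2)},\qquad|\alpha|=1,\quad\alpha^4\ne1, \tag{5}$$
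*and, indexing the periods by the punctures, one of the following holds.*

- **(I)** *$c'$ is real, and $T_\alpha=T_{-\alpha}=-T_{\bar\alpha}=-T_{-\bar\alpha}$.*
- **(II)** *$c'$ is imaginary, and the vectors $T_\alpha=-T_{-\alpha}$ and $T_{\bar\alpha}=-T_{-\bar\alpha}$ are linearly independent.*

These are the classical Weierstrass data of the singly and doubly periodic Scherk surfaces, respectively.

*Proof.* Call a component of $\pi^{-1}\{s>2\}$ a *wing*. On a wing over $a_j$, with $\zeta=s+it$, integration gives
$$Y=Y_0-\frac{s\nu_j+tT_j}{2\pi}+O(e^{-s}),\qquad\langle Y-Y_0,n_j\rangle=\operatorname{Re}(\beta e^{-\zeta})+O(e^{-2s}), \tag{6}$$
with the corresponding estimates for derivatives. Here $\beta\ne0$, because $\langle v(z),n_j\rangle$ has a simple zero at $a_j$. Thus, for large $s$, the wing is a nearly flat graph over a half-plane with normal $n_j$.

Let $V$ be the span of $G$. Every point of $V$ is within a bounded distance of $G$.

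*The case $\dim V=3$ is impossible.* Two of the four distinct normals are not parallel. The corresponding wings contain arbitrarily large, nearly flat discs. A translation in $G$ brings their centres within a bounded distance, and the discs then meet transversely.

*Suppose $\dim V=2$.* Let $e$ be a unit normal to $V$. The height $\langle Y,e\rangle$ descends to a nonconstant harmonic function on the punctured sphere $\Sigma$. It is therefore unbounded above and below. So $Y$ crosses every plane parallel to $V$ transversely at some point.

If $n_j=\pm e$, suitable translates of a wing over $a_j$ converge smoothly to such a plane. This gives a transverse self-intersection. Hence $n_j\neq\pm e$ and $\langle\nu_j,e\rangle\ne0$ for every $j$, so each wing goes up or down.

Two wings going up contain arbitrarily large, nearly flat discs centred at the same height. Translating as before shows that their normals are parallel. The same holds for wings going down. After relabelling, therefore, $n_2=-n_1$ and $n_4=-n_3$. The vectors $T_1,T_2$ lie on the line $V\cap n_1^\perp$, and $T_3,T_4$ lie on the line $V\cap n_3^\perp$. They span $V$ and sum to zero, so $T_2=-T_1$ and $T_4=-T_3$.

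*Suppose $\dim V=1$.* Translation by $T_k$ preserves the asymptotic plane of a wing over $a_j$. Write $T_k=\mu T_j$. By (6), the graph functions of the wing and its translate differ by
$$\operatorname{Re}\bigl(\beta(e^{-2\pi i\mu}-1)e^{-\zeta}\bigr)+O(e^{-2s}).$$
Unless $\mu\in\mathbb Z$, this difference has nondegenerate zeros, which are transverse intersections. Exchanging $j$ and $k$ gives $T_k=\pm T_j$.

By (4), the $\nu_j$ are now four coplanar vectors of equal length with sum zero. They form two opposite pairs. If $\nu_j=-\nu_k$, then $T_j=-T_k$ would force $n_j=n_k$. Hence $T_j=T_k$ and $n_j=-n_k$.

In both cases the normals form two antipodal pairs. Rotate them to $\pm\alpha,\pm\bar\alpha$. Since $\Theta$ has simple poles at the punctures and no zeros, it takes the form (5). The third components of its periods around $\alpha$ and $-\alpha$ both equal $\pi ic'/(\alpha^2-\bar\alpha^2)$, a nonzero real multiple of $c'$. When $\dim V=1$, the $\nu_j$ are horizontal, so $c'$ is real. When $\dim V=2$, the relation $T_\alpha=-T_{-\alpha}$ makes $c'$ imaginary. ∎

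For a closed curve $\Gamma$ in $S$, write $\oint_\Gamma\Theta=i\mathcal F(\Gamma)$, with $\mathcal F(\Gamma)\in\mathbb R^3$. In both cases of Lemma 4,
$$\mathcal F\not\equiv0. \tag{7}$$
Indeed, go positively around $\alpha$, and then around $-\alpha$, negatively in case (I) and positively in case (II). This loop closes up in $S$, and by (4) its flux is $2\nu_\alpha$.

**Lemma 5.** *In Lemma 3, suppose that the $X_k$ are embedded. Then Lemma 4 applies to $Y$. Moreover, if $\tau$ is a deck transformation of $\mathbb D\to S$, then on each compact set $\psi_k\circ\tau=\psi_k$ for all large $k$.*

*Proof.* By (1), $\psi_k^*\Phi_k\to\pi^*\Theta$. After translations, $X_k\circ\psi_k\to Y$ smoothly on compact sets. A transverse self-intersection of $Y$ would persist in $X_k$, so there is none.

The maps $\psi_k$ and $\psi_k\circ\tau$ both lift $\pi$, and $g_k$ is locally injective along their images. On a disc where both are defined, they therefore agree everywhere or nowhere. If the assertion fails, there is a subsequence along which they eventually agree nowhere on each compact disc.

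Both $X_k\circ\psi_k$ and $X_k\circ\psi_k\circ\tau$ converge to $Y$. After reparametrizations $\varphi_k,\varphi_k'$ tending to the identity, they are normal graphs over $Y$ of functions $u_k,u_k'\to0$. If $u_k(p)=u_k'(p)$, injectivity of $X_k$ gives
$$\psi_k(\varphi_k(p))=\psi_k(\tau\varphi_k'(p)).$$
Applying $g_k$ gives $\pi(\varphi_k(p))=\pi(\varphi_k'(p))$. Since the two points are close, $\varphi_k(p)=\varphi_k'(p)$. Then $\psi_k$ and $\psi_k\circ\tau$ agree at that point, a contradiction.

So $u_k-u_k'$ has no zeros on discs exhausting $\mathbb D$. It solves a linear elliptic equation whose coefficients converge to those of the Jacobi equation of $Y$. Divide it by its value at $0$. Harnack's inequality and elliptic estimates yield, along a subsequence, a positive Jacobi function on $\mathbb D$. This contradicts [3, 5], since $Y$ is complete and nonflat. ∎

## 4. Two Liouville lemmas

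Let $S$ and $\Theta$ be as in Lemma 4, and lift $s$ and $\gamma_0$ to $S$. The group $G$ acts cocompactly on $\{s\le2\}$. Each $T_j$ has infinite order, so each component of $\{s>2\}$ is a half-plane $\operatorname{Re}\zeta>2$.

Call a holomorphic function $h$ on $S$:

- *affine* if $dh$ descends to a holomorphic form on $\Sigma$ with at most simple poles at the punctures;
- *admissible* if there is $t\in\mathbb R$ such that $\operatorname{Re}\oint_\Gamma h\Theta=t\,\mathcal F(\Gamma)$ for every closed curve $\Gamma$ in $S$.

The admissible functions form a real vector space containing the complex constants. This space is invariant under $G$ and closed under locally uniform convergence.

If $h$ is affine, then $h_\tau=h\circ\tau-h$ is constant for each $\tau\in G$. If all $h_\tau$ vanish, then $dh$ has no residues, so $h$ is constant.

**Lemma 6.** *A holomorphic function $f$ on $S$ with $|df|_{\gamma_0}\le Cs$ is affine.*

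*Proof.* We first show that a bounded holomorphic function $u$ on $S$ is constant. Fix $\tau\in G$ and put $m=\sup|u\circ\tau-u|$. By the Phragmén–Lindelöf principle in the half-planes, $m$ is also the supremum over $\{s\le2\}$.

Translate a maximizing sequence into a compact set by elements of $G$. Since $G$ is abelian, Montel's theorem gives a bounded holomorphic function $u_\infty$ such that $|u_\infty\circ\tau-u_\infty|$ attains its maximum $m$. This difference is thus constant, and iterating $\tau$ gives $m=0$. Hence $u$ descends to $\Sigma$ and is constant.

Now put $u=f\circ\tau-f$. Each $x\in\{s\le2\}$ is joined to $\tau x$ inside $\{s\le2\}$ by a path of bounded length, obtained by lifting a loop with period $\tau$. So $u$ is bounded on $\{s\le2\}$. On the half-planes it is $O(s^2)$. By Phragmén–Lindelöf it is bounded on $S$, and hence constant.

Thus $df$ descends to $\Sigma$. Near $a_j$ we have $df/d\zeta=O(|\log|z-a_j||)$, so $df/d\zeta$ has a removable singularity. ∎

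**Lemma 7.** *An affine admissible function is constant.*

*Proof.* After adding an imaginary constant to $h$, we may assume
$$\operatorname{Re}\oint_\Gamma h\Theta=0\quad\text{for all closed curves }\Gamma\subset S. \tag{8}$$
Comparing $\Gamma$ with $\tau\Gamma$ gives $\operatorname{Re}(ih_\tau)\mathcal F(\Gamma)=0$. By (7), every $h_\tau$ is real.

*Case (II).* Take based loops in $\Sigma$ whose real periods $\tau,\tau'$ form a basis of $G$. Let $\Pi,\Pi'$ be their complex $\Theta$-periods. Their commutator lifts to a closed curve in $S$, along which the integral of $h\Theta$ is $h_\tau\Pi'-h_{\tau'}\Pi$. By (8),
$$h_\tau\,\tau'-h_{\tau'}\,\tau=0.$$
Hence $h_\tau=h_{\tau'}=0$, and $h$ is constant.

*Case (I).* Put
$$A=\frac{z^2-\alpha^2}{z^2-\bar\alpha^2},\qquad J=\frac{z-\alpha}{z+\alpha}.$$
The function $\log A$ is single-valued on $S$. If $h$ is nonconstant, comparison of residues shows that it is a nonzero real multiple of $i(\log A+\kappa)$, for some $\kappa\in\mathbb C$.

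By (5), the component of $\Theta$ in the direction $(\operatorname{Re}\alpha,-\operatorname{Im}\alpha,0)$ is $-\frac{c'}4\,d\log J$. Since $c'$ is real, (8) gives
$$\operatorname{Im}\oint_\Gamma(\log A+\kappa)\,d\log J=0. \tag{9}$$

Choose $p$ near $\alpha$ and $q$ near $-\alpha$. Let $\Gamma$ run from $q$ to $p$, circle $\alpha$ positively, return to $q$ along the same path in $\Sigma$, and circle $-\alpha$ negatively. This curve is closed in $S$.

On the return path, $\log A$ has increased by $2\pi i$. The two paths therefore contribute
$$-2\pi\bigl(\log|J(p)|-\log|J(q)|\bigr)$$
to (9). The two circles contribute
$$2\pi\bigl(\log|A(p)|+\log|A(q)|+2\operatorname{Re}\kappa\bigr)+o(1)$$
as $p\to\alpha$ and $q\to-\alpha$. Both $|A/J|(\alpha)$ and $|AJ|(-\alpha)$ equal $4/|\alpha^2-\bar\alpha^2|$. Consequently
$$\operatorname{Re}\kappa=-\log\frac4{|\alpha^2-\bar\alpha^2|}\le-\log2.$$
Interchanging $\alpha$ and $\bar\alpha$ replaces $\log A$ and $\kappa$ by their negatives. The same calculation then gives $\operatorname{Re}\kappa\ge\log2$, a contradiction. ∎

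## 5. The gradient estimate

**Proposition 8.** *There are an integer $N\ge5$ and a constant $C_0$ with the following property. If $X$ is embedded and $|\sigma|\le\mu$ on $B(x,R)$, then*
$$|\nabla\sigma^N|(x)\le C_0\,\mu^{N-1}\,\frac{s(x)}{R^2}. \tag{10}$$

*Proof.* By scaling, it suffices to treat $\mu=1$. Suppose the statement is false. For every $N\ge5$, there are an embedded surface and a ball $B(x,R)$ on which $|\sigma|\le1$, such that
$$\Psi=\frac{\delta^2\,|\nabla\sigma^N|}{s}$$
exceeds $N^{N+1}$ at $x$. Let $q$ maximize $\Psi$ in the ball. We usually suppress the dependence on $N$, and pass to subsequences as $N\to\infty$.

**Step 1. For large $N$, we have $\delta(q)>s(q)$ and $s(q)\le4$.**

All quantities in this step are evaluated at $q$. If $\delta\le s$, Lemma 1(b) gives $|\nabla\sigma|\le2C/\delta$. Then $\Psi\le2CN$, which is impossible for large $N$.

Suppose that $\delta>s>4$. The ball $B(q,s/2)$ lies in $B(x,R)$ and in the flat region (3). The function $\log|\nabla\sigma^N|$ is harmonic near $q$. The maximum principle and Lemma 2 give
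$$0\ge\Delta\log\Psi\ge\frac{|\sigma|^2}{s^2}-\frac{48}{s\delta}.$$
Thus $|\sigma|^2\delta/s\le48$. Lemma 1(b) gives $|\nabla\sigma|\le2C/s$. Since $N\ge5$ and $|\sigma|\le1$,
$$\Psi\le2CN|\sigma|^{N-1}(\delta/s)^2\le2\cdot48^2\,CN.$$
This is again impossible for large $N$.

**Step 2. Rescaling gives a Scherk surface.**

On $B(q,\delta(q)/4)$, maximality of $\Psi$ gives $|\nabla\sigma^N|\le4s\,|\nabla\sigma^N|(q)$. Dilate the surface by
$$t=\max\left(|\sigma(q)|,\ |\nabla\sigma^N|(q)^{1/(N+1)}\right).$$
Since $\delta(q)>s(q)\ge1$, we have $(t\delta(q))^{N+1}\ge\Psi(q)\ge N^{N+1}$.

On the dilated surface put $W=\sigma^N$ and $\varepsilon=|\nabla W|(q)>0$. Then
$$\max(|W(q)|,\varepsilon)=1,\qquad|\nabla W|\le4\varepsilon s\quad\text{on }B(q,N/4). \tag{11}$$

Fix $\rho>0$ and follow a path of length at most $\rho$ from $q$. As long as $|\sigma|\le2$, we have $s\le4+2\rho$, and (11) gives
$$|\sigma|^N\le1+4\rho(4+2\rho).$$
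For large $N$, continuity shows that this holds along the whole path. Hence
$$\limsup_{N\to\infty}\ \sup_{B(q,\rho)}|\sigma|\le1.$$

Use the map $\iota$ of Lemma 1(a) at $q$. The functions $W\circ \iota$ are uniformly bounded. By the normalization in (11), they subconverge to a holomorphic function that is not identically zero. Therefore $|\sigma\circ \iota|=|W\circ \iota|^{1/N}\to1$ outside a discrete set. By Montel's theorem, $\sigma\circ \iota$ subconverges to a constant $1/c$ with $|c|=1$.

Since $s(q)\le4$, we may assume that $g(q)$ converges in $\Sigma$. Lemmas 3 and 5 now give maps $\psi_N$, points $o_N$ and a Scherk surface $(S,\Theta)$.

**Step 3. The variation of $\sigma$ has an admissible limit.**

By (2) and (11), the functions
$$f_N=\frac{W\circ\psi_N-W(q)}{\varepsilon}$$
subconverge to a holomorphic function $f$ with $|df|_{\gamma_0}\le4s$ and $|df|_{\gamma_0}(0)=1$. By Lemma 5, $f$ descends to $S$. By Lemma 6, it is a nonconstant affine function.

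We may assume $W(q)\to W_0$ and $\varepsilon\to\varepsilon_0$, where $\max(|W_0|,\varepsilon_0)=1$. Then
$$W\circ\psi_N\to W_\infty=W_0+\varepsilon_0f\not\equiv0.$$
On each compact set, $W\circ\psi_N$ eventually has no zeros. By Hurwitz's theorem, $W_\infty$ has no zeros.

Using the principal logarithm, put
$$h_N=\frac N\varepsilon\log\frac{\sigma\circ\psi_N}{\sigma(q)}.$$
Then $h_N(o_N)=0$ and $dh_N=df_N/(W\circ\psi_N)$. So $h_N$ converges locally uniformly to a function $h$. By Lemma 5 it descends to $S$, and
$$dh=\frac{df}{W_0+\varepsilon_0f}. \tag{12}$$

We claim that $h$ is admissible. Write $1/\sigma(q)=c\,\rho_Ne^{i\theta_N}$, with $\rho_N\to1$ and $\theta_N\to0$. Since $\varepsilon/N\to0$, equation (1) gives
$$\psi_N^*\Phi=\rho_Ne^{i\theta_N}\left(1-\frac\varepsilon N\bigl(h+o(1)\bigr)\right)\Theta.$$
Let $\Gamma$ be a closed curve in $S$. By Lemma 5, $\psi_N$ maps a lift of $\Gamma$ to a closed curve for large $N$. The real period of $\Phi$ along that curve vanishes. Dividing by $\rho_N\varepsilon/N$, we obtain
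$$\operatorname{Re}\oint_\Gamma h\Theta=-\lim_{N\to\infty}\frac{N\sin\theta_N}{\varepsilon}\,\mathcal F(\Gamma).$$
By (7), the scalars $N\sin\theta_N/\varepsilon$ converge. This proves the claim.

**Step 4. Contradiction.**

If $\varepsilon_0=0$, then (12) shows that $h$ is affine and nonconstant. This contradicts Lemma 7.

If $\varepsilon_0>0$, choose $\tau\in G$ with $f_\tau\ne0$. By (12), as $k\to\infty$,
$$d(k\,h\circ\tau^k)=\frac{k\,df}{W_\infty+k\varepsilon_0f_\tau}\longrightarrow\frac{df}{\varepsilon_0f_\tau}.$$
After subtracting constants, the admissible functions $k\,h\circ\tau^k$ converge to the nonconstant affine function $f/(\varepsilon_0f_\tau)$. This also contradicts Lemma 7. ∎

## 6. Proof of Theorem A

Rotate the embedded surface $X$ so that the four omitted values are finite. Fix $N$ and $C_0$ as in Proposition 8.

**Proposition 9.** *The function $\sigma$ is bounded.*

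*Proof.* Suppose that it is unbounded.

**Step 1. Choice of a point and a scale.**

Fix $x_0\in M$. For $\varepsilon>0$, completeness gives a point $p$ minimizing
$$|\sigma|^{-1/16}+\varepsilon\,d(x_0,\cdot).$$
Put
$$m=|\sigma(p)|,\qquad\ell=\frac{m^{-1/16}}{16\varepsilon},\qquad L=m\ell.$$
As $\varepsilon\to0$, the minimum value tends to $0$. Hence $m\to\infty$, $L\to\infty$, and $p\ne x_0$ for small $\varepsilon$.

Let $b(x)=d(x_0,x)-d(x_0,p)$. Minimality gives
$$|\sigma(x)|\le m\left(1-\frac{b(x)}{16\ell}\right)^{-16}\qquad\text{whenever }b(x)<16\ell. \tag{13}$$
In particular, $|\sigma|\le Hm$ on $B(p,8\ell)$, where $H=2^{16}$.

Along a minimizing geodesic from $p$ to $x_0$ we have $b=-d(p,\cdot)$. Differentiating (13) at $p$ in this direction gives $|\nabla\sigma|(p)\ge m/\ell$. Integrating along the geodesic and using (2) gives, for small $\varepsilon$,
$$s(p)\le s(x_0)+\int_0^\infty m\left(1+\frac t{16\ell}\right)^{-16}dt=s(x_0)+\frac{16}{15}L\le2L.$$

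For the rest of this proof, use the metric $\gamma/\ell^2$, and put
$$\hat\sigma=\sigma/m,\qquad\hat s=s/L.$$
Then $|\nabla\hat s|\le|\hat\sigma|$. On the flat region $\{s>2\}$, equality holds and $\hat s$ is harmonic. We have shown that
$$|\hat\sigma(p)|=1,\qquad|\nabla\hat\sigma|(p)\ge1,\qquad\hat s(p)\le2,\qquad|\hat\sigma|\le H\ \text{ on }B(p,8). \tag{14}$$
Apply (10) in the original metric with $\mu=Hm$ and $R=\ell$. With $C_1=C_0H^{N-1}$, it becomes
$$|\nabla\hat\sigma^N|\le C_1\hat s\quad\text{on }B(p,7). \tag{15}$$
In particular, $\hat s(p)\ge N/C_1$.

**Step 2. Test points.**

Let $r_\varepsilon$ be the distance from $p$ to $\{s\le2\}$, with $r_\varepsilon=\infty$ if this set is empty. The function $\hat s\circ\exp_p$ is positive and harmonic on $D(r_\varepsilon)$, and its gradient has length $1$ at the origin. Harnack's inequality gives
$$r_\varepsilon\le2\hat s(p)\le4.$$
Also $r_\varepsilon\ge(N/C_1-2/L)/H$, which is bounded away from zero for small $\varepsilon$. Choose the positive real axis to point towards a nearest point of $\{s\le2\}$.

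Along a sequence $\varepsilon\to0$ we have $r_\varepsilon\to r>0$, and
$$\hat s\circ\exp_p\to u,\qquad\hat\sigma\circ\exp_p\to\phi$$
locally uniformly on $D(r)$. Here $u$ is positive and harmonic, $\phi$ is holomorphic, $|\nabla u|=|\phi|$, and $\phi'(0)\ne0$. Moreover $u(0)\ge r/2$. Harnack's inequality and the Lipschitz bound on $\hat s$ give
$$\frac{r-t}4\le u(t)\le H(r-t)\qquad(0\le t<r).$$
By the mean value theorem, there are points $t$ arbitrarily close to $r$ with $|\phi(t)|\ge1/4$. The zeros of $\phi'$ are isolated. So for every $\Lambda>0$ there is $w\in D(r)$ with
$$\Lambda\sqrt{u(w)}<1,\qquad|\phi(w)|>\tfrac15,\qquad\phi'(w)\ne0. \tag{16}$$

**Step 3. The maximum principle.**

Fix a large constant $\Lambda$, choose $w$ as in (16), and put $x=\exp_pw$. Let $\delta$ be the cutoff of $B(p,7)$. On this ball define
$$V=\log|\hat\sigma|+\log\delta-\Lambda\sqrt{\hat s},\qquad U=\log\frac{|\nabla\hat\sigma^N|}{C_1(2+7H)}.$$
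By (14) and (15),
$$V\le\log(7H),\qquad U\le\log\frac{\hat s}{2+7H}\le0.$$
By (16), for small $\varepsilon$ we have $V(x)\ge-3$, and $U(x)$ is bounded below. Choose $\eta>0$, independent of $\varepsilon$, such that $\eta U(x)\ge-1$.

Let $q$ maximize $V+\eta U$ on $B(p,7)$. The maximum is at least $-4$, so $V(q)\ge-4$. Hence
$$|\hat\sigma(q)|\ge\frac{e^{-4}}7,\qquad\delta(q)\ge\frac{e^{-4}}H,\qquad\Lambda\sqrt{\hat s(q)}\le4+\log(7H). \tag{17}$$
Also $\eta U(q)\ge-4-\log(7H)$. Thus $\hat s(q)$ has a positive lower bound independent of $\varepsilon$, and $s(q)=L\hat s(q)>4$ for small $\varepsilon$.

Put $r'=\hat s(q)/(2H)$. By (17), if $\Lambda$ exceeds an absolute constant, then $r'\le\min(1,\delta(q))$. On $B(q,r')$ we then have $s\ge s(q)/2>2$. So this ball is flat, and $\log|\hat\sigma|$ and $U$ are harmonic near $q$. Lemma 2 gives, at $q$,
$$0\ge\Delta(V+\eta U)\ge\frac{\Lambda|\hat\sigma|^2}{4\hat s^{3/2}}-\frac{24H}{\hat s\,\delta}.$$
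Therefore
$$\Lambda\le\frac{96H\sqrt{\hat s(q)}}{|\hat\sigma(q)|^2\,\delta(q)}.$$
Together with (17), this bounds $\Lambda$ by an absolute constant. Since $\Lambda$ can be chosen arbitrarily large, we have a contradiction. ∎

**Conclusion of the proof.** Apply (10) with $\mu=\sup_M|\sigma|$ and let $R\to\infty$. It follows that $\sigma$ is a nonzero constant. By (2),
$$g:(M,|\sigma|^2\gamma)\to(\Sigma,\gamma_0)$$
is a local isometry from a complete surface, and hence a covering. By (1), the lift of $X$ to the universal cover is, up to translation, the immersion $Y$ with $c=1/\sigma$. It has no transverse self-intersections, because $X$ is embedded. By Lemma 4, $X(M)$ is a singly or doubly periodic Scherk surface. ∎

## 7. Immersed surfaces

### Embeddedness is necessary

Let $\sigma$ be any bounded holomorphic function without zeros on $\mathbb D$. Then $\Phi=\pi^*\Phi_0/\sigma$ defines a complete minimal immersion of $\mathbb D$ whose Gauss map omits four points.

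Immersed extremal surfaces can also have flat points. On $\mathbb D$ take
$$g(w)=\pi(w^2),\qquad\Phi=g^*\Phi_0/w.$$
This form is holomorphic and has no zeros. The immersion is complete, because $|\Phi|\ge|g^*\Phi_0|$ and $w\mapsto w^2$ is a proper map of $\mathbb D$. Its Gauss map omits four points, and $w=0$ is a flat point. Thus the flat point conjecture, as stated in [11, Conjecture 5.4], fails for immersed surfaces. Theorem A proves it for embedded surfaces.

### Proof of Theorem B

By the Huber–Osserman theorem [15], $M$ is a compact Riemann surface $\overline M$ with finitely many punctures. The data $g$ and $\Phi=v(g)\omega$ extend meromorphically to $\overline M$, and $\Phi$ has a pole at every puncture.

Rotate so that $e$ is vertical. The omitted values $a_1,a_2,a_3$ then lie on a circle $|z|=\rho$, with $0<\rho<\infty$. Suppose that all vertical fluxes vanish. Then $g\omega=dF$ for a meromorphic function $F$ on $\overline M$.

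Put $Q(z)=\prod_{j=1}^3(z-a_j)$ and define a meromorphic $1$-form by
$$\vartheta=\frac{dg^2}{Q(g)^2\,\omega},\qquad\text{so that}\qquad\vartheta\,\Phi=g^*\!\left(\frac{v(z)\,dz^2}{Q(z)^2}\right).$$
The quadratic differential in parentheses is holomorphic away from the $a_j$, including at $\infty$. Since $\Phi$ has no zeros on $\overline M$, both $\vartheta$ and $\vartheta\,dF$ are holomorphic wherever $g\notin\{a_1,a_2,a_3\}$. Hence so is $F\vartheta$.

Let $p\in\overline M$ be a point where $g$ takes the value $a_j$, with multiplicity $k$. Such points exist because $g$ is nonconstant, and they are punctures. Since $a_j\ne0,\infty$, the function $F$ has a pole at $p$, say of order $l\ge1$. Therefore
$$\operatorname{Res}_p(F\vartheta)=\operatorname{Res}_p\left(\frac F{dF}\cdot\frac{g\,dg^2}{Q(g)^2}\right)=-\frac{k^2}l\,\frac{a_j}{Q'(a_j)^2}.$$
For points on the circle,
$$(a_i-a_j)^2=-a_ia_j\,|a_i-a_j|^2/\rho^2.$$
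So each $a_j/Q'(a_j)^2$ is a positive multiple of $1/(a_1a_2a_3)$. All these residues lie on one open ray, contradicting the residue theorem.

Finally, $g=z^2$ and $\omega=z^{-4}dz$ define a complete minimal immersion of $\mathbb C\setminus\{0\}$ with finite total curvature and zero flux. Its Gauss map omits $0$ and $\infty$, so the bound two is sharp. ∎
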